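\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\sn}{\mathsf n}
\newcommand{\se}{\mathsf e}
\newcommand{\so}{\mathsf s}
\newcommand{\sw}{\mathsf w}
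\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The Lifshitz--Slyozov law for subcritical droplets\\ under Kawasaki dynamics at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ising lattice gas under Kawasaki dynamics in a box $\Lambda\subset\Z^2$ of side $2L+1$ whose boundary is in contact with a particle reservoir. Neighboring particles have binding energy $-U<0$, every particle costs an energy $\Delta>0$, and the inverse temperature $\beta$ is large but fixed. We prove that a liquid droplet of linear size $R$, smaller than the critical size by a power of $\log L$, evaporates in time $R^3$, up to powers of $\log L$. This is the time scale predicted by Lifshitz and Slyozov. At phase coexistence, $\Delta=2U$, we also prove that the relaxation time is $L^2$ and that a box filled with liquid reaches equilibrium in time $L^3$, again up to logarithms. The proof combines an exact virial identity for the planar Ising measure with a moving particle estimate whose weights depend on the configuration.

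\medskip\noindent
{\it AMS} 2020 {\it subject classifications.} 60J27; 60K35; 82C20; 82C24; 82C26
\end{abstract}

\section{Introduction}

A weakly supersaturated vapor is metastable because small liquid droplets evaporate. Only a droplet that exceeds a critical size can start the condensation. A theory of this phenomenon has to say which droplets are critical, how long one waits for one of them, and how the other droplets evolve. The standard microscopic model is the Ising lattice gas with Kawasaki dynamics, in which particles hop and are locally conserved. It has been analyzed in great detail in the limit $\beta\to\infty$, by the pathwise and the potential theoretic methods \cite{OV,BH}. We mention \cite{HOS,BHN,GOS} for a finite box with open boundary, \cite{BJ} for the hexagonal lattice, and \cite{B1,B2,GL} for large volumes. In this limit a droplet changes by isolated activated moves, and time scales are read off from energy barriers.

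In this paper the temperature is low but {\it fixed}, and the droplets are large. A subcritical droplet then has a fluctuating boundary, contains bubbles, and is surrounded by an interacting gas. Its lifetime is set by the transport of matter. Lifshitz and Slyozov \cite{LS} predicted that the lifetime is the cube of the linear size. This dynamical exponent $z=3$ underlies the $t^{1/3}$ law of Ostwald ripening, and it is supported by simulations of the lattice gas \cite{Hu}. One half of the prediction, that the evolution cannot be faster, follows from the conservation law and the dissipation of free energy, in the spirit of \cite{KO}. The difficult half is that the droplet does disappear on this time scale, whatever shapes it takes on the way.

Our goal is to prove both halves. In Theorem \ref{thm:life} we show that a subcritical droplet of size $R$ lives for a time between $cR^3$ and $R^3(\log L)^C$. The box may be much larger than the critical droplet, so the metastable regime is included. In Theorem \ref{thm:gap} we show that at phase coexistence the relaxation time is $L^2$, up to logarithms. In Theorem \ref{thm:liquid} we show that a box filled with liquid nevertheless needs the longer time $L^3$ to reach equilibrium, and that this time is enough, up to logarithms.

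\subsection{Comparison with vanishing temperature and with Glauber dynamics}

Our starting point is the last of the main theorems of Baldassarri and Jacquier \cite{BJ}, which decides, as $\beta\to\infty$, which quasi-regular hexagons shrink and which grow. Its counterpart on the square lattice is in \cite{HOS}. These proofs exhibit a path of low energy, and such a path says little once entropy competes with energy. At fixed temperature the relaxation time of Kawasaki dynamics is known to be of order $L^2$ under a strong mixing condition \cite{LY,CM}, which excludes droplets. For a closed box with free boundary condition it can be exponentially large at low temperature \cite{CCM}. We know of no earlier upper bound with the correct exponent in the presence of an interface.

For the non-conservative Glauber dynamics, metastability at fixed temperature is treated in \cite{SS,GMV}. There a droplet is expected to shrink in time $L^2$. Bodineau and Martinelli \cite{BM} proved lower bounds of the expected order for the relaxation time and the logarithmic Sobolev constant with plus boundary condition. The upper bound on the mixing time was quasi-polynomial in \cite{LMST}, and Ganguly and Gheissari \cite{GG} recently made it polynomial at all subcritical temperatures. These results do not give the exponent for Kawasaki dynamics, for two reasons. We need spin-flip estimates with sharp exponents, which we prove in Section \ref{sec:virial}. Moreover, the usual comparison between the two dynamics loses a factor $L^2$, so even a sharp estimate would give $L^4$ in place of $L^3$. We recover the missing factor by showing that only flips near the interface are needed, and that these can be supplied by the reservoir at a lower cost.

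Several ideas come from elsewhere. The virial identity is derived from the irreversible flip rates that preserve the planar Ising measure, found by K\"unsch \cite{Ku} and studied in \cite{GB}. Exchanging two samples on a cluster of disagreement goes back to \cite{vdB}, and we use a martingale decomposition as in \cite{LY}. The conditioning on a sublattice and the induction in Lemma \ref{lem:move} follow the moving particle lemmas of \cite{SY,Qu}. Effective resistance appears in this context in \cite{Ch}. The lower bound on the lifetime uses the method of Davies \cite{Da}.

\subsection{Outline of the paper}

Section \ref{sec:model} contains the model and the results. In Section \ref{sec:contours} we control the small contours. In Section \ref{sec:virial} we prove the virial identity and deduce Hardy inequalities for spin flips. In Section \ref{sec:transfer} we turn them into inequalities for Kawasaki dynamics. The theorems are proved in Section \ref{sec:proofs}.

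\section{Model and results}\label{sec:model}

\subsection{Definition of the model}

We write $|x|$ for the sup norm. Let $\Lambda=\Lambda_L=\{x\in\Z^2:|x|\le L\}$ and $\partial^-\Lambda=\{x:|x|=L\}$. A configuration $\eta\in\{0,1\}^\Lambda$ is extended by zero outside $\Lambda$. It has $|\eta|$ particles and energy
\begin{equation}
H(\eta)=-U\sum_{\{x,y\}}\eta(x)\eta(y)+\Delta|\eta|,
\end{equation}
where the sum is over nearest-neighbor bonds. We identify each site with the unit square centered at it, and denote by $\partial\eta$ the set of dual edges that separate an occupied site from an empty one. Then $H=\frac U2|\partial\eta|-(2U-\Delta)|\eta|$, so the Gibbs measure is
\begin{equation}
\mu_h(\eta)\propto u^{|\partial\eta|}e^{h|\eta|},\qquad u=e^{-\beta U/2},\qquad h=\beta(2U-\Delta).
\end{equation}
The parameter $h$ is the supersaturation, and the two phases coexist at $h=0$. We always assume $|h|\le1$, and we write $\mu=\mu_0$.

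\subsection{Local Kawasaki dynamics}

Let $\eta^{xy}$ be $\eta$ with the values at $x$ and $y$ exchanged, and let $\eta^x$ be $\eta$ with the value at $x$ flipped. Put $\nabla_{xy}f(\eta)=f(\eta^{xy})-f(\eta)$ and $\nabla_xf(\eta)=f(\eta^x)-f(\eta)$. The process $(\eta_t)_{t\ge0}$ runs in continuous time and has two kinds of moves:
\begin{itemize}
\item $\eta\to\eta^{xy}$ for every nearest-neighbor bond $\{x,y\}\subset\Lambda$;
\item $\eta\to\eta^x$ for every $x\in\partial^-\Lambda$, which models the reservoir.
\end{itemize}
A move $\eta\to\eta'$ has rate $e^{-\beta[H(\eta')-H(\eta)]_+}$. This is the local model of \cite{HOS,BHN}, except that the reservoir acts directly on the outer layer of interacting sites. The generator $\cL$ is reversible for $\mu_h$. Its Dirichlet form is bounded above and below by constant multiples of
\begin{equation}
\cK(f)=\sum_{\{x,y\}\subset\Lambda}\mu_h[(\nabla_{xy}f)^2]+\sum_{x\in\partial^-\Lambda}\mu_h[(\nabla_xf)^2].
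\end{equation}

\subsection{Evaporation: heuristics}

The free energy of a droplet of size $R$ has a surface term of order $R$ and a volume term of order $-hR^2$. For $h>0$ the critical size is therefore of order $1/h$. If $|h|R\ll1$, the chemical potential at the droplet exceeds that of the reservoir by an amount of order $1/R$. In two dimensions this drives a current of order $1/R$, divided by the resistance $1+\log(L/R)$. The droplet contains about $R^2$ particles, so it should live for a time $R^3$, up to a logarithm. Equivalently, it has a free energy $R$ to lose, and loses it at rate $R^{-2}$. Our proof establishes this rate as a lower bound on a Dirichlet eigenvalue.

\subsection{Model-independent definitions and notations}

We write $\PP_\nu$ for the law of the process with initial distribution $\nu$. The {\it relaxation time} $t_{\rm rel}$ is the inverse of the spectral gap of $\cL$. A {\it Hardy inequality} bounds the mean of $f^2\Psi$, for a given function $\Psi\ge0$, by a Dirichlet form of $f$ plus a small multiple of the mean of $f^2$.

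The letter $A$ denotes absolute constants. The letters $c,C$ denote positive constants that may depend on $\beta U$. Their values change from line to line.

\subsection{Model-dependent definitions}

We use Peierls contours with a slightly coarser notion of connectedness than usual.
\begin{itemize}
\item For $z\in2\Z^2$, the {\it cell} $z$ is the set of the four corners of the site $z$. The cells partition the dual vertices. The {\it support} $\supp\omega\subset2\Z^2$ of a set $\omega$ of dual edges is the set of cells that contain an endpoint of one of its edges. Two edges are {\it adjacent} if their supports intersect.
\item A finite set $\omega$ of dual edges is {\it even} if all its vertex degrees are even. Then $\omega=\partial\eta$ for a unique finite configuration $\eta$, whose set of occupied sites we call $\Int\omega$.
\item A {\it contour} $\gamma$ is a non-empty even set that is connected for the above adjacency. Its {\it length} satisfies $|\supp\gamma|\le|\gamma|\le12|\supp\gamma|$. Contours are {\it compatible} if their supports are disjoint. The contours of $\eta$ are the connected components of $\partial\eta$. We identify a compatible family with the union of its members.
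\item The {\it width} of a set of cells is the least $m$ such that the set fits in an $m\times m$ square of cells. The width of a contour is that of its support. A contour is {\it small} if its width is at most
\[
k=\lceil100\log L\rceil,
\]
and {\it large} otherwise. We denote by $\Gamma=\Gamma(\eta)$ the family of large contours of $\eta$, and we put $N=|\supp\Gamma|$.
\item A {\it droplet} is a non-empty compatible family $\Gamma_0$ of large contours with $\Int\Gamma_0\subset\Lambda$. The associated {\it droplet state} is $\nu_{\Gamma_0}=\mu_h(\,\cdot\mid\Gamma=\Gamma_0)$. It describes liquid in $\Int\Gamma_0$ and vapor outside, each with its thermal fluctuations. The {\it evaporation time} is
\[
\tau=\inf\{t\ge0:\Gamma(\eta_t)=\emptyset\}.
\]
\end{itemize}

\subsection{Main results}

Throughout, $\beta U$ is fixed and larger than a suitable absolute constant.

\begin{theorem}[Lifetime of a subcritical droplet]\label{thm:life}
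There is $C$, and for every $\rho>0$ there is $c_\rho>0$, such that the following holds for all $L$ large enough, depending on $\rho$. Let $\Gamma_0$ be a droplet whose length $R=|\Gamma_0|$ satisfies
\[
R\ge(\log L)^{C},\qquad |h|R\le(\log L)^{-C}.
\]
\begin{itemize}
\item[(i)] We have $\PP_{\nu_{\Gamma_0}}\big(\tau>R^3(\log L)^C\big)\le e^{-R}$.
\item[(ii)] If $\Int\Gamma_0$ contains a square of side at least $\rho R$, then $\PP_{\nu_{\Gamma_0}}\big(\tau\le c_\rho R^3\big)\le e^{-R}$.
\end{itemize}
\end{theorem}

For example, let $h\downarrow0$ and $L\sim h^{-a}$ with any $a>1$, so that the vapor is metastable. For a square droplet of length $R\sim h^{-b}$ with $0<b<1$, we obtain $\log\tau/\log R\to3$ in probability. Part (i) makes no assumption on the shape of the droplet or on the number of its components.

\begin{theorem}[Relaxation time]\label{thm:gap}
There are $c,C$ such that, for $L$ large and $|h|L\le(\log L)^{-C}$,
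\[
cL^2\le t_{\rm rel}\le L^2(\log L)^C.
\]
\end{theorem}

\begin{theorem}[Equilibration of a box filled with liquid]\label{thm:liquid}
Let $\nu$ be the droplet state with $\Int\Gamma_0=\Lambda$. There are $c,C$ such that, as $L\to\infty$ with $|h|L\le(\log L)^{-C}$,
\[
\|\PP_\nu(\eta_t\in\cdot)-\mu_h\|_{\rm TV}\longrightarrow
\begin{cases}
1&\text{if } t\le cL^3,\\
0&\text{if } t\ge L^3(\log L)^C.
\end{cases}
\]
\end{theorem}

We refer to Section \ref{sec:proofs} for the proofs.

\begin{remark}
For the mixing time from the worst initial configuration, these theorems give only the bounds $cL^3$ and $L^4(\log L)^C$. We do not treat temperatures close to the critical one, or droplets within a logarithmic factor of the critical size. The identity in Section \ref{sec:identity} is specific to the square lattice, and the hexagonal lattice of \cite{BJ} would require its own version.
\end{remark}

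\section{Contour estimates}\label{sec:contours}

Until Section \ref{sec:moving} we take $h=0$. We always assume that $L$ is large. We use without mention that changing boundedly many occupation variables changes the weight of a configuration by a bounded factor.

For a finite $V\subset\Z^2$, let $\mu_V$ be the Gibbs measure on $V$ with all other sites empty, and put
\[
\cD_V(f)=\sum_{x\in V}\mu_V[(\nabla_xf)^2],\qquad \cD=\cD_\Lambda.
\]
As a tool we use the single-site heat-bath dynamics on $V$. It is monotone in the initial configuration and in the boundary condition. Its Dirichlet form satisfies $c\cD_V\le\cE_V\le\cD_V$.

We call $V$ {\it simply connected} if $\Z^2\setminus V$ is connected by steps of sup norm one. Let $P(m)$ be the least constant $P\ge1$ such that $\Var_{\mu_V}(f)\le P\,\cD_V(f)$ for all $f$ and all simply connected $V$ contained in a translate of $\Lambda_m$. We have
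\begin{equation}\label{eq:crude}
P(m)\le e^{Cm}
\end{equation}
by the usual canonical path argument \cite{Ma}. Indeed, flip the sites where two configurations differ in lexicographic order. Each intermediate configuration and its complementary one have together the same energy as the two endpoints, up to $O(m)$. For the same sets $V$ and for $0\le f\le1$, the heat-bath semigroup satisfies
\begin{equation}\label{eq:conv}
\sup|Q_tf-\mu_V[f]|\le\exp\big(Cm^2-ct/P(m)\big).
\end{equation}

The symbol $\ell$ denotes a deterministic factor of the form $C(kP(2k))^C$, whose value changes from line to line. In Proposition \ref{prop:poly} we show that $\ell\le(\log L)^C$.

\subsection{Geometrical properties}

The {\it block} of a cell $z$ is $z+\{-1,0,1\}^2$, the set of sites with a corner in that cell. For a site $x$, let $Z_x$ be the set of the at most four cells that contain its corners. A contour {\it meets} a set of cells if its support does. For a rectangle $B$ of cells, let $\cG_B$ be the $\sigma$-algebra generated by the contours whose support is not contained in $B$.

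\begin{lemma}\label{lem:geom}
Let $V$ be simply connected.
\begin{itemize}
\item[(i)] Configurations on $V$ are in bijection with compatible families of contours $\gamma$ with $\Int\gamma\subset V$.
\item[(ii)] Let $\omega_0$ be the union of the contours that generate $\cG_B$. Under $\mu_V(\,\cdot\mid\cG_B)$ we have $\eta=\one_{\Int\omega_0}+\zeta$ modulo $2$, where $\zeta$ has law $\mu_{V'}$. Here $V'\subset V$ is $\cG_B$-measurable, simply connected, and contained in the convex hull of $B$. Both $V'$ and $\zeta$ are determined by $\eta$ on the blocks of $B$.
\item[(iii)] For every $r$, the event that some contour has width greater than $r$ is increasing.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma$ be a contour of $\eta$. We first note that
\begin{equation}\label{eq:parity}
\text{if $x,y$ lie in a common block and $\eta(x)=\eta(y)$, then }\one_{\Int\gamma}(x)=\one_{\Int\gamma}(y).
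\end{equation}
Indeed, a path from $x$ to $y$ inside the block crosses $\partial\eta$ an even number of times. The crossed edges are mutually adjacent, so either all or none of them belong to $\gamma$.

(i) Sites at distance one lie in a common block. By \eqref{eq:parity}, $\one_{\Int\gamma}$ is constant, hence zero, outside $V$. Conversely, the interior of a compatible family is the symmetric difference of the interiors of its members.

(ii) The set $Z=(2\Z^2\setminus B)\cup\supp\omega_0$ is connected in $2\Z^2$. Let $V'$ be $V$ minus the blocks of $Z$. It is simply connected and contained in the convex hull of $B$. A contour $\gamma$ does not meet $Z$ if and only if $\one_{\Int\gamma}$ is constant on each block of $Z$, that is, vanishes on all of them. So the contours that may be added to $\omega_0$ are those with $\Int\gamma\subset V'$, and (i) applies. Finally, $Z$ and $\partial\zeta$ are determined by the edges of $\partial\eta$ with an endpoint in a cell of $B$.

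(iii) Link two occupied sites if they lie in a common block. The width of a cluster of linked sites is defined as that of the union of the sets $Z_x$ over its sites. The occupied sites along a contour belong to one cluster, which is at least as wide as the contour. Conversely, by \eqref{eq:parity} every cluster is contained in the interior of some contour, which is at least as wide as the cluster. Hence the largest width of a contour equals the largest width of a cluster, and the latter is increasing in $\eta$.
\end{proof}

A {\it contour gas} is a law $\nu$ on the compatible subfamilies $\alpha$ of a given finite set of contours, with $\nu(\alpha)\propto u^{|\alpha|}$, where $|\alpha|$ is the total length. Examples are $\mu_V$ and the law of the small contours given $\Gamma$. For a compatible family $a$ and $F\ge0$ we have the Peierls bound
\begin{equation}\label{eq:peierls}
\nu\big[\one\{a\text{ is a subfamily of }\alpha\}\,F(\alpha\setminus a)\big]\le u^{|a|}\,\nu[F].
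\end{equation}
Given a set $Z$ of at most $25$ cells, there are at most $A^m$ sets of $m$ edges all of whose components meet $Z$. There are also at most $A^m$ contours of length $m$ with a given site in their interior. We take $u$ so small that $Au\le e^{-4}$ for each of the finitely many absolute constants $A$ below. The length of a contour is at least its width, so under $\mu_V$ a contour of width greater than $r$ is present with probability at most $C|V|e^{-2r}$.

\subsection{Conditioning on the large contours}

For a cell $z$, put $\delta_zf(\alpha)=f(\alpha)-f(\alpha\setminus\gamma)$ if $\alpha$ has a small contour $\gamma$ with $z\in\supp\gamma$, and $\delta_zf(\alpha)=0$ otherwise.

\begin{lemma}\label{lem:swap}
Let $\nu$ be a gas of small contours and let $x\in\Z^2$. There is a coupling of $\alpha,\tilde\alpha\sim\nu$ in which $\tilde\alpha$ is independent of the contours of $\alpha$ that meet $Z_x$, and such that for all $f$
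\[
\EE\big[(f(\alpha)-f(\tilde\alpha))^2\big]\le C\sum_ze^{-|z-x|}\,\nu[(\delta_zf)^2].
\]
\end{lemma}

\begin{proof}
Let $\alpha,\alpha'$ be independent with law $\nu$. The {\it cluster} $\cC$ of $Z_x$ consists of the contours of $\alpha$ and of $\alpha'$ that are joined to $Z_x$ by a chain of such contours with intersecting supports. Exchange $\alpha$ and $\alpha'$ on $\cC$, and call the result $(\tilde\alpha,\tilde\alpha')$. This is a weight-preserving involution. The contours of $\alpha$ meeting $Z_x$ are those of $\tilde\alpha'$ meeting $Z_x$, so they are independent of $\tilde\alpha$. Since $\alpha\setminus\cC=\tilde\alpha\setminus\cC$, symmetry gives
\[
\EE[(f(\alpha)-f(\tilde\alpha))^2]\le4\,\EE[(f(\alpha)-f(\alpha\setminus\cC))^2].
\]
List the contours of $\cC$ so that each one meets $Z_x$ or the support of an earlier one, and erase them in this order. Let $a\subset\alpha$ and $a'\subset\alpha'$ be the families erased before step $j$, and let $m=|a|+|a'|\ge j-1$. The change of $f$ at step $j$ is either zero or $-\delta_zf(\alpha\setminus a)$ for some $z$ with $|z-x|\le2m+1$. All components of $a\cup a'$ meet $Z_x$, so there are at most $A^m$ possible pairs $(a,a')$ for given $m$. We use $(\sum_jt_j)^2\le\sum_j2^jt_j^2$ and apply \eqref{eq:peierls} to both samples. This yields
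\[
\EE[(f(\alpha)-f(\alpha\setminus\cC))^2]\le\sum_{m\ge0}2(2Au)^m\sum_{|z-x|\le2m+1}\nu[(\delta_zf)^2],
\]
which gives the claim.
\end{proof}

Let $\cF_x$ be the $\sigma$-algebra generated by $\Gamma$ and by the contours that meet $Z_x$.

\begin{lemma}\label{lem:cond}
Let $V\subset\Lambda$ be simply connected. Given $f$, put $G=\mu_V[f^2\mid\Gamma]^{1/2}$ and $G_x=\mu_V[f^2\mid\cF_x]^{1/2}$. For $x\in V$,
\begin{align}
(\nabla_xG_x)^2&\le\mu_V[(\nabla_xf)^2\mid\cF_x],\label{eq:G1}\\
\mu_V[(G_x-G)^2\mid\Gamma]&\le\ell\sum_{y\in V}e^{-(|x-y|-2k)_+}\mu_V\big[\one\{\Gamma(\eta^y)=\Gamma(\eta)\}(\nabla_yf)^2\,\big|\,\Gamma\big].\label{eq:G2}
\end{align}
Moreover,
\begin{equation}\label{eq:G3}
\cD_V(G)\le\ell\,\cD_V(f),\qquad \mu_V[\Var(f\mid\Gamma)]\le\ell\,\cD_V(f).
\end{equation}
\end{lemma}

\begin{proof}
A flip at $x$ does not affect the contours that do not meet $Z_x$. It also preserves the union of $Z_x$ with the supports of the contours that do. Hence it maps each atom of $\cF_x$ onto an atom of $\cF_x$, and multiplies all weights in the atom by the same factor. The triangle inequality in $L^2$ gives \eqref{eq:G1}.

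We next show that
\begin{equation}\label{eq:erase}
\mu_V[(\delta_zf)^2\mid\Gamma]\le4k^2P(k)\sum_{y\in V,\,|y-z|\le2k}\mu_V\big[\one\{\Gamma(\eta^y)=\Gamma(\eta)\}(\nabla_yf)^2\,\big|\,\Gamma\big].
\end{equation}
A small contour through $z$ has its support in one of the $k^2$ squares $B\ni z$ of $k\times k$ cells. Fix such a $B$. Every contour supported in $B$ is small, so $\Gamma$ is $\cG_B$-measurable. Condition on $\cG_B$, and let $\bar f$ be the conditional mean of $f$. We have
\[
(f(\alpha)-f(\alpha\setminus\gamma))^2\le2(f(\alpha)-\bar f)^2+2(f(\alpha\setminus\gamma)-\bar f)^2.
\]
By \eqref{eq:peierls}, the contours through $z$ supported in $B$ therefore contribute at most $4\Var(f\mid\cG_B)$. By Lemma \ref{lem:geom}(ii), this is at most $4P(k)\sum_{y\in V'}\mu_V[(\nabla_yf)^2\mid\cG_B]$. Flips in $V'$ preserve $\Gamma$, so \eqref{eq:erase} follows.

Apply Lemma \ref{lem:swap} to the small contours given $\Gamma$. The triangle inequality gives $(G_x-G)^2\le\EE[(f(\alpha)-f(\tilde\alpha))^2\mid\cF_x]$, and \eqref{eq:erase} then gives \eqref{eq:G2}. The first bound in \eqref{eq:G3} follows by summing
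\[
\mu_V[(\nabla_xG)^2]\le C\mu_V[(\nabla_xG_x)^2]+C\mu_V[(G_x-G)^2]
\]
over $x$.

For the second bound, enumerate the relevant cells as $z_1,z_2,\dots$ and, given $\Gamma$, reveal the contours through these cells one cell at a time. At each step the unrevealed contours form a contour gas. By Lemma \ref{lem:swap} with $x=z_i$, the $i$-th martingale increment of $f$ has second moment at most $C\sum_ze^{-|z-z_i|}\mu_V[(\delta_zf)^2]$. Sum over $i$ and use \eqref{eq:erase}.
\end{proof}

\section{Virial identity and Hardy inequalities}\label{sec:virial}

\subsection{The virial identity}\label{sec:identity}

For a gas in the continuum, a dilation of space expresses the surface tension through derivatives of the distribution. The next lemma is a lattice substitute. Let $\Pi(\eta)$ be the number of bonds from an occupied site to a site outside $\Lambda$, and let $\theta=2u^2/(1-u^2)$.

\begin{lemma}\label{lem:virial}
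There is a function $Y=\sum_{p\in\Z^2}Y_p$ of $\omega=\partial\eta$ with the following properties.
\begin{itemize}
\item[(i)] $Y_p$ depends only on the edges of $\omega$ within distance $3$ of $p$, vanishes if there are none, and satisfies $|Y_p|\le A$.
\item[(ii)] $Y\ge|\omega|/2$.
\item[(iii)] For every $F$, $\ \big|\Cov_\mu\big(F,\,Y+15\theta(L+1)\Pi\big)\big|\le CL\sum_{x\in\Lambda}\mu[|\nabla_xF|]$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a function $d$ {\it odd at} $x\in\Lambda$ if $\mu(\eta)d(\eta)=-\mu(\eta^x)d(\eta^x)$ for all $\eta$. In that case
\begin{equation}\label{eq:odd}
\mu[Fd]=-\tfrac12\mu[d\,\nabla_xF].
\end{equation}
A vertex of $\omega$ is {\it straight} if it has two collinear edges and no others, a {\it turn} if it has two perpendicular edges and no others, and a {\it crossing} if it has four edges. Their numbers $v_s,v_t,v_c$ satisfy $|\omega|=v_s+v_t+2v_c$.

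{\bf Step 1: the identity.} For $x\in\Z^2$, let $\sn_x,\se_x,\so_x,\sw_x\in\{0,1\}$ indicate whether the north, east, south and west sides of $x$ belong to $\omega$. Define
\[
d^1_x=(\se_x-\sw_x)(\theta+\sn_x+\so_x),\qquad d^2_x=(\sn_x-\so_x)(\theta+\se_x+\sw_x).
\]
These are linear combinations of the directed flip rates of \cite{Ku}. For $x\in\Lambda$ they are odd at $x$. Indeed, if $\se_x=\sw_x$, then $d^1_x$ vanishes before and after the flip. Otherwise the flip changes the sign of $\se_x-\sw_x$, replaces $j=\sn_x+\so_x$ by $2-j$, and multiplies the weight by $u^{2-2j}$. By the choice of $\theta$ we have $\theta+j=u^{2-2j}(\theta+2-j)$ for $j=0,1,2$.

We compute $\sum_{x\in\Z^2}x_1d^1_x$. The sum $\sum_xx_1(\se_x-\sw_x)$ is minus the number of vertical edges of $\omega$. For a dual vertex $q$, let $l_q,r_q,a_q,b_q$ indicate the edges of $\omega$ to its left, to its right, above it and below it. Evenness gives $(l_q-r_q)(a_q+b_q)=l_q-r_q$. Hence
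\begin{align*}
\sum_xx_1(\se_x-\sw_x)(\sn_x+\so_x)&=\sum_q\big[(q_1-\tfrac12)l_q-(q_1+\tfrac12)r_q\big](a_q+b_q)\\
&=\sum_qq_1(l_q-r_q)-\tfrac12(v_t+4v_c),
\end{align*}
and the last sum is the number of horizontal edges. Adding the same computation for $d^2$, we get
\[
\sum_{x\in\Z^2}(x_1d^1_x+x_2d^2_x)=(1-\theta)|\omega|-v_t-4v_c=v_s-2v_c-\theta|\omega|=:W.
\]
A site outside $\Lambda$ has at most one side in $\omega$, and if it has one it contributes $-\theta(L+1)$. Therefore
\begin{equation}\label{eq:virial}
W+\theta(L+1)\Pi=\sum_{x\in\Lambda}(x_1d^1_x+x_2d^2_x).
\end{equation}

{\bf Step 2: crossings.} A {\it defect} is a rectangle of one or two sites that has more than half of its boundary edges in $\omega$. Every defect is contained in $\Lambda$. Let $D$ be their number. Follow one of the four arms of a crossing. If the first or the second vertex on it is not straight, then the crossing is a corner of a defect. So at least $v_c-4D$ crossings have eight straight vertices attached in this way. A straight vertex is attached to at most one crossing on each side. Hence $8(v_c-4D)\le2v_s$, that is,
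\begin{equation}\label{eq:cross}
2v_c\le\tfrac12v_s+8D.
\end{equation}

{\bf Step 3: turns.} Consider the pairs $(x,q)$, with $q$ a corner of the site $x$, such that $x$ has exactly two sides in $\omega$ and exactly one of them ends at $q$. Then $x\in\Lambda$, and $q$ is straight or a turn. Let $J$ be the number of such pairs with $q$ a turn, minus the number with $q$ straight. A flip at $x$ preserves the weight and the defining condition, and switches the type of $q$. So the contribution of $(x,q)$ to $J$ is odd at $x$.

Let $q$ be a turn and let $qq'$ be one of its edges. The vertex $q'$ is straight for at most $2v_s$ turns. Otherwise $q'$ has an edge perpendicular to $qq'$. Let $x$ be the site that has this edge and $qq'$ as sides. Either $x$ is a defect with corner $q$, or $(x,q)$ is one of the above pairs. There are at most $4v_s$ pairs with $q$ straight, so
\begin{equation}\label{eq:turn}
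v_t\le6v_s+4D+J.
\end{equation}
By \eqref{eq:cross}, $v_s\le2(v_s-2v_c)+16D$. Combining this with \eqref{eq:cross} and \eqref{eq:turn},
\begin{equation}\label{eq:length}
|\omega|\le\tfrac{15}2v_s+12D+J\le15(v_s-2v_c)+132D+J.
\end{equation}

{\bf Step 4: defects.} For a rectangle $r\subset\Lambda$ of one or two sites, let $j_r$ be the number of its $|\partial r|$ boundary edges that are in $\omega$, and put
\[
D'=\sum_ru^{|\partial r|-2j_r}\,\one\{2j_r<|\partial r|\}.
\]
Let $\eta^r$ be $\eta$ flipped on $r$. This flip multiplies the weight by $u^{|\partial r|-2j_r}$, so
\begin{equation}\label{eq:defect}
\mu[F(D-D')]=\sum_r\mu\big[\one\{r\text{ is a defect}\}(F(\eta)-F(\eta^r))\big].
\end{equation}
An edge lies on the boundary of at most eight rectangles, so $D'(\omega)-D'(\emptyset)\le8u^2|\omega|$. We set
\[
Y=15W+J+132\big(D-D'+D'(\emptyset)\big).
\]
Assigning each term to a nearby site gives (i). By \eqref{eq:length}, $Y\ge(1-15\theta-1056u^2)|\omega|$, which gives (ii). Property (iii) follows from \eqref{eq:odd}, \eqref{eq:virial} and \eqref{eq:defect}.
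\end{proof}

\subsection{The boundary term and the small contours}

The term $\Pi$ is the pressure on the boundary. It carries a factor $L$, but it has the favorable sign up to a gradient term.

\begin{lemma}\label{lem:wall}
For $F\ge0$ and $y\in\Lambda$,
\[
-\Cov_\mu(F,\eta(y))\le\ell\sum_{x\in\Lambda,\,|x-y|\le2k}\mu[|\nabla_xF|]+2e^{-k}\mu[F].
\]
\end{lemma}

\begin{proof}
Let $V=\Lambda\cap(y+\Lambda_{2k})$ and $\chi(\eta)=\eta(y)$. Let $B$ be the rectangle of cells within distance $2k$ of $y$, and use the notation of Lemma \ref{lem:geom}(ii) for $\mu$. By the Peierls bound, $y\in\Int\omega_0$ with probability at most $e^{-k}$. Otherwise $\eta(y)=\zeta(y)$. Since $V'\subset V$, monotonicity gives $\mu[\chi]\le\mu_V[\chi]+e^{-k}$.

Let $Q_t$ be the heat-bath semigroup on $\{0,1\}^\Lambda$ that updates only the sites of $V$, and let $\cA$ be its generator. It is reversible for $\mu$. The function $Q_t\chi$ is smallest at the empty configuration. By \eqref{eq:conv} there is $t\le\ell$ such that, everywhere,
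\[
Q_t\chi\ge\mu_V[\chi]-e^{-k}\ge\mu[\chi]-2e^{-k}.
\]
Finally, $Q_t\chi-\chi=\cA\varphi$, where $\varphi=\int_0^tQ_s\chi\,ds$ takes values in $[0,t]$. By reversibility, $\mu[F\cA\varphi]\le t\sum_{x\in V}\mu[|\nabla_xF|]$.
\end{proof}

\begin{lemma}\label{lem:signal}
We have $\mu[Y\mid\Gamma]-\mu[Y]\ge N/4-L^{-30}$.
\end{lemma}

\begin{proof}
Fix $\Gamma$. Let $\alpha$ have the law of the small contours given $\Gamma$. Let $\alpha'$ be independent of $\alpha$, with the law of the small contours given that there is no large one. We estimate
\[
\varepsilon_p=\big|\EE[Y_p(\Gamma\cup\alpha)]-Y_p(\Gamma)-\EE[Y_p(\alpha')]\big|.
\]
Let $Z$ be the set of cells within distance $4$ of $p$. The probability that a contour of $\alpha$ or $\alpha'$ meets $Z$ is at most $Au$. Hence $\varepsilon_p\le Au$. We use this for the at most $81N$ sites $p$ for which $Z$ intersects $\supp\Gamma$.

For the other sites, $Y_p(\Gamma)=0$ and $Y_p(\Gamma\cup\alpha)=Y_p(\alpha)$. Form the cluster of $Z$ as in Lemma \ref{lem:swap}. If it does not meet $\supp\Gamma$, exchange $\alpha$ and $\alpha'$ on it. This preserves the joint law and interchanges $Y_p(\alpha)$ and $Y_p(\alpha')$. So $\varepsilon_p$ is at most $A$ times the probability that the cluster meets $\supp\Gamma$. By \eqref{eq:peierls},
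\[
\varepsilon_p\le\sum_{z\in\supp\Gamma}\ \sum_{m\ge1,\ 2m\ge|p-z|-4}(Au)^m.
\]
Altogether $\sum_p\varepsilon_p\le AuN\le N/4$. We conclude because $Y(\Gamma)\ge|\Gamma|/2\ge N/2$ and
\[
|\EE[Y(\alpha')]-\mu[Y]|\le CL^2\mu(N>0)\le L^{-30}.\qedhere
\]
\end{proof}

\subsection{Hardy inequalities for spin flips}

\begin{proposition}\label{prop:hardyL}
For all $f$, $\ \mu[f^2N]\le\ell L^2\,\cD(f)+L^{-20}\mu[f^2]$.
\end{proposition}

\begin{proof}
Let $G=\mu[f^2\mid\Gamma]^{1/2}$. Lemmas \ref{lem:signal}, \ref{lem:virial}(iii) and \ref{lem:wall}, applied with $F=G^2$, give
\[
\mu[G^2N]\le\ell L\sum_x\mu[|\nabla_xG^2|]+L^{-25}\mu[G^2].
\]
If $\nabla_xG(\eta)\ne0$, then $\eta$ or $\eta^x$ has a large contour that meets $Z_x$. At the cost of a constant factor we may assume that $\eta$ does, which leaves at most $9N$ sites $x$. Since $|\nabla_xG^2|\le2G|\nabla_xG|+(\nabla_xG)^2$, the Cauchy--Schwarz inequality gives
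\[
\sum_x\mu[|\nabla_xG^2|]\le C\mu[G^2N]^{1/2}\cD(G)^{1/2}+C\cD(G).
\]
Hence $\mu[G^2N]\le\ell L^2\cD(G)+L^{-20}\mu[G^2]$, and we conclude by \eqref{eq:G3}.
\end{proof}

\begin{lemma}\label{lem:mono}
Let $V_1\subset V_2$ be finite, and let $\Psi$ be an increasing function. If the inequality $\mu_V[f^2\Psi]\le\cE_V(f)+\varepsilon\mu_V[f^2]$ holds for all $f$ with $V=V_2$, then it holds for all $f$ with $V=V_1$.
\end{lemma}

\begin{proof}
The least possible $\varepsilon$ is the top eigenvalue of the heat-bath generator plus $\Psi$. By the Feynman--Kac formula it equals $\lim_{t\to\infty}t^{-1}\log\EE\exp\int_0^t\Psi(\zeta_s)\,ds$, where $\zeta_s$ is the heat-bath dynamics on $V$ started from the empty configuration. The dynamics on $V_1$ can be coupled so that it stays below the dynamics on $V_2$.
\end{proof}

\begin{proposition}\label{prop:poly}
We have $P(m)\le m^C$ for all $m\ge2$. Consequently $\ell\le(\log L)^C$.
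\end{proposition}

\begin{proof}
Let $V\subset\Lambda$ be simply connected. The event $\{N>0\}$ is increasing by Lemma \ref{lem:geom}(iii). So Proposition \ref{prop:hardyL} and Lemma \ref{lem:mono} give
\[
\mu_V[f^2\one_{N>0}]\le\ell L^2\cD_V(f)+L^{-20}\mu_V[f^2].
\]
Subtract a constant from $f$ so that $\mu_V[f\mid N=0]=0$. Then $\mu_V[f^2\one_{N=0}]\le\ell\cD_V(f)$ by \eqref{eq:G3}. Adding the two bounds gives $\Var_{\mu_V}(f)\le\ell L^2\cD_V(f)$. In other words, for all large $L$,
\[
P(L)\le CL^2\big(kP(2k)\big)^C.
\]
By \eqref{eq:crude}, $P(2k)\le e^{Ck}\le L^C$, and the claim follows.
\end{proof}

From now on $\ell$ denotes a factor of the form $(\log L)^C$. Proposition \ref{prop:hardyL} is sharp only for contours of size comparable to $L$. We now extend it to all scales. Put
\[
\Psi=\frac{\one_{N>0}}N+\frac N{L^2}.
\]

\begin{proposition}\label{prop:hardy}
For all $f$, $\ \mu[f^2\Psi]\le\ell\,\cD(f)+L^{-15}\mu[f^2]$.
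\end{proposition}

\begin{proof}
Let $k\le r\le2L$, and let $T_r$ be the event that some contour has width greater than $r$. Such a contour is large also for the threshold $\lceil100\log(3r)\rceil$ that belongs to the box $V=\Lambda_{3r}$, and its support has more than $r$ cells. Apply Proposition \ref{prop:hardyL} in this box to $f-\mu_V[f]$, and use the bound $P(3r)\le\ell r^2$ from the last proof. We obtain
\begin{align*}
\mu_V[f^2\one_{T_r}]&\le2\mu_V[(f-\mu_V[f])^2\one_{T_r}]+2\mu_V(T_r)\,\mu_V[f^2]\\
&\le\ell r\,\cD_V(f)+e^{-k}\mu_V[f^2].
\end{align*}
By Lemma \ref{lem:mono}, the same holds for every subset $V$ of a translate of $\Lambda_{3r}$ by a vector of $2\Z^2$.

Consider the squares $B$ of $3r\times3r$ cells placed on a grid of mesh $r$ cells. A contour with width in $(r,2r]$ is supported in one of them, and each site lies in the convex hull of at most nine of them. Condition on $\cG_B$, apply the last inequality to $\zeta$ on $V'$, and sum over the squares that intersect $\Lambda$. This gives
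\[
\mu\big[f^2\,\one\{\text{some contour has width in }(r,2r]\}\big]\le\ell r\,\cD(f)+CL^2e^{-k}\mu[f^2].
\]
On this event $N>r$. Divide by $r$ and sum over $r=k,2k,4k,\dots$ to bound the first term of $\Psi$. The second is bounded by Proposition \ref{prop:hardyL}.
\end{proof}

\section{From spin flips to particle exchanges}\label{sec:transfer}

In Kawasaki dynamics a flip requires the transport of a particle from or to the reservoir. We will see that the reservoir can sustain flips whose {\it total} rate is of order $1/\log L$, and that they may be placed according to the current configuration.

\begin{definition}
Non-negative functions $a=(a_x)_{x\in\Lambda}$ are {\it admissible weights} if
\[
\sum_{x\in\Lambda}\big(a_x(\eta)+a_x(\eta^x)\big)\le1\qquad\text{for all }\eta.
\]
\end{definition}

\subsection{Concentrating the flips near the large contours}

We first deal with flips that create a large contour out of small ones. For $x\in\Lambda$, let $B_x$ be the rectangle of cells within distance $3k$ of $x$. Let $V_x$ be the set $V'$ of Lemma \ref{lem:geom}(ii) for $V=\Lambda$ and $B=B_x$. Let $M_x$ be the event that some large contour is supported in $B_x$.

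\begin{lemma}\label{lem:medium}
There is a function $w_x$ with values in $(0,3]$, depending only on the sites within distance $4k$ of $x$, such that $w_x(\eta^y)\le\ell\,w_x(\eta)$ for $y\in V_x$, and for all $g$
\[
\mu\big[g^2(\one_{M_x}+w_x)\big]\le\ell\,\mu\Big[w_x\sum_{y\in V_x}(\nabla_yg)^2\Big]+CL^{-25}\mu[g^2].
\]
\end{lemma}

\begin{proof}
Condition on $\cG_{B_x}$. Let $Q_s$ and $\cA$ be the heat-bath semigroup and generator for $\zeta$ on $V_x$. Put $\varepsilon=e^{-k}\le L^{-100}$. By the Peierls bound, $M_x$ has conditional probability at most $\varepsilon$. By \eqref{eq:conv} and Proposition \ref{prop:poly}, there is a deterministic $T\in[1,\ell]$ such that $Q_s\one_{M_x}\le\varepsilon+e^{2-2s/T}$ for all $s\ge0$. Choose $t$ with $e^{t/T}=\varepsilon^{-1/2}$, and define $w=w_x>0$ by
\[
w^2=\varepsilon^{1/2}+\frac1T\int_0^te^{s/T}Q_s\one_{M_x}\,ds.
\]
Then $\varepsilon^{1/4}\le w\le3$, and $w$ is local by Lemma \ref{lem:geom}(ii). Integration by parts in $s$ gives
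\begin{equation}\label{eq:lyap}
-T\cA(w^2)\ge\one_{M_x}+w^2-10\varepsilon^{1/2}.
\end{equation}
In particular $\cA(w^2)\le10w^2$. The flip rates lie in $[c,1]$, so $c\,w^2(\eta^y)\le(10+|V_x|)w^2(\eta)$ for $y\in V_x$.

Multiply \eqref{eq:lyap} by $g^2/w$ and integrate. For $w_1,w_2>0$ we have
\[
(w_1^2-w_2^2)\Big(\frac{g_1^2}{w_1}-\frac{g_2^2}{w_2}\Big)\le(w_1+w_2)(g_1-g_2)^2.
\]
By reversibility, the left side therefore becomes at most $T\mu[w\sum_{y\in V_x}(\nabla_yg)^2]$. The right side becomes at least $\mu[g^2(\frac13\one_{M_x}+w-10\varepsilon^{1/4})]$.
\end{proof}

Let $S(\eta)$ be the set of $y\in\Lambda$ that are within distance $4k$ of both $\supp\Gamma(\eta)$ and $\supp\Gamma(\eta^y)$. Put
\[
N'=\sum_{x\in\Lambda}w_x,\qquad b_y=\one_{y\in S}+\sum_{x\in\Lambda}w_x\one_{y\in V_x}.
\]
The conditions $y\in S$ and $y\in V_x$ are invariant under the flip at $y$. Hence, by Lemma \ref{lem:medium},
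\begin{equation}\label{eq:count}
\sum_y\big(b_y(\eta)+b_y(\eta^y)\big)\le\ell\,(N+N')(\eta).
\end{equation}

\begin{lemma}\label{lem:weighted}
For all $g$, $\ \mu[g^2(\Psi+N')]\le\ell\sum_y\mu[b_y(\nabla_yg)^2]+L^{-10}\mu[g^2]$.
\end{lemma}

\begin{proof}
The term with $N'$ is bounded by Lemma \ref{lem:medium}. Let $G=\mu[g^2\mid\Gamma]^{1/2}$. Since $\mu[g^2\Psi]=\mu[G^2\Psi]$, by Proposition \ref{prop:hardy} it suffices to prove
\[
\cD(G)\le\ell\sum_y\mu[b_y(\nabla_yg)^2]+L^{-20}\mu[g^2].
\]
There are two cases in which $\nabla_xG(\eta)$ can be non-zero.

{\bf Case 1.} Both $\eta$ and $\eta^x$ have a large contour that meets $Z_x$. This event $I_x$ is $\cF_x$-measurable and invariant under the flip at $x$, and it implies $x\in S$. By \eqref{eq:G1},
\[
\mu[\one_{I_x}(\nabla_xG)^2]\le C\mu[\one_{x\in S}(\nabla_xg)^2]+C\mu\big[\one\{\Gamma\text{ meets }Z_x\}(G_x-G)^2\big].
\]
Apply \eqref{eq:G2} to the last term. If $\Gamma$ meets $Z_x$, $|x-y|\le3k$ and $\Gamma(\eta^y)=\Gamma(\eta)$, then $y\in S$. The pairs with $|x-y|>3k$ contribute at most $\ell L^4e^{-k}\mu[g^2]$ in total.

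{\bf Case 2.} Exactly one of $\eta,\eta^x$ has such a contour. At the cost of a constant factor we may assume that it is $\eta^x$, and we call this event $I'_x$. That contour consists of sides of $x$ and of edges of small contours of $\eta$ that meet $Z_x$. Hence $\eta^x\in M_x$. Moreover, these small contours have total length at least $k-4$, so $\mu(I'_x\mid\Gamma)\le Ce^{-k}$. Since $(\nabla_xG)^2\le G(\eta)^2+G(\eta^x)^2$ and $M_x$ is determined by $\Gamma$,
\[
\mu[\one_{I'_x}(\nabla_xG)^2]\le Ce^{-k}\mu[g^2]+C\mu[\one_{M_x}g^2].
\]
We conclude by Lemma \ref{lem:medium}.
\end{proof}

It remains to normalize the weights. A cell can enter or leave $\supp\Gamma$ under a flip at $y$ only if it belongs to $Z_y$ or, before or after the flip, to the support of a small contour that meets $Z_y$. Together with the locality of $w_x$, this gives
\begin{equation}\label{eq:lip}
|\nabla_yN|+|\nabla_yN'|\le Ck^2.
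\end{equation}
Let $E_n=\{0<N\le n\}$ for $1\le n<L$, and let $E_L=\{N>0\}$.

\begin{proposition}\label{prop:adm}
For every $n\in[1,L]$ there are admissible weights $a$ such that, for all $g$,
\[
\mu[g^2\one_{E_n}]\le\ell n^2\sum_y\mu[a_y(\nabla_yg)^2]+\tfrac14\mu[g^2].
\]
\end{proposition}

\begin{proof}
Let $m\ge k^3$ and $\Xi=m+N+N'$. By \eqref{eq:lip}, a flip changes $\Xi$ by a factor at most $2$, and
\[
\big(\nabla_y(g\,\Xi^{-1/2})\big)^2\le4\,\Xi^{-1}(\nabla_yg)^2+\ell\,\Xi^{-3}g^2.
\]
By \eqref{eq:count}, the weights $a_y=b_y/(\ell\,\Xi)$ are admissible for a suitable $\ell$. Apply Lemma \ref{lem:weighted} to $g\,\Xi^{-1/2}$. We obtain a factor $\ell_1=(\log L)^{C}\ge k^3$, independent of $m$, such that
\[
\mu[g^2\Theta]\le\ell_1\sum_y\mu[a_y(\nabla_yg)^2]+L^{-10}\mu[g^2],\qquad
\Theta=\frac{\Psi+N'}\Xi-\ell_1\frac{N+N'}{\Xi^3}.
\]
Choose $m=16\ell_1n$. Since $\Psi\le m+N$, the first term of $\Theta$ is at least $\Psi/(m+N)$. This is at least $1/(2nm)$ on $E_n$: use $\Psi\ge1/N$ if $0<N\le n$, and $\Psi\ge N/L^2$ if $N>n=L$. The subtracted term is at most $\ell_1/m^2$. Hence $2nm\,\Theta\ge\one_{E_n}-\frac18$, and the claim follows.
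\end{proof}

\subsection{Moving particles from the reservoir}\label{sec:moving}

We now allow $|h|\le1$. Let $\Lambda^e=\Lambda\cap2\Z^2$, and let $\cH$ be the $\sigma$-algebra generated by the sites outside $\Lambda^e$. An edge that joins two different cells is not a side of a site of $2\Z^2$, and such edges determine the supports of all contours of width at least two. Hence {\it $N$ is $\cH$-measurable}. This is the reason for using cells.

\begin{lemma}\label{lem:move}
Let $g=\mu_h[f^2\mid\cH]^{1/2}$ and let $a$ be admissible. Then
\[
\sum_x\mu_h[a_x(\nabla_xg)^2]\le C\log L\;\cK(f),\qquad\max_x\mu_h[(\nabla_xf)^2]\le C\log L\;\cK(f).
\]
\end{lemma}

\begin{proof}
Given $\cH$, the variables $\eta(z)$, $z\in\Lambda^e$, are independent with means in $[c,1-c]$. The mean of $\eta(z)$ depends only on the number of occupied neighbors of $z$, which we call the {\it type} of $z$. There are five types. Write $\|F\|=\mu_h[F^2\mid\cH]^{1/2}$, and let $d(z,z')=\|\nabla_{zz'}f\|$. For $x\in\Lambda\setminus\Lambda^e$, fix $z(x)\in\Lambda^e$ at distance one from $x$. Put
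\[
\mathsf K=\sum_{z\sim z'}d(z,z')^2+\sum_{z\in\partial\Lambda^e}\|\nabla_zf\|^2+\sum_{x\in\Lambda\setminus\Lambda^e}d(x,z(x))^2,
\]
where $z\sim z'$ are neighbors in the grid $\Lambda^e$, and $\partial\Lambda^e$ is the outer layer of this grid. Each move in $\mathsf K$ is a composition of boundedly many nearby moves of the dynamics. Hence $\mu_h[\mathsf K]\le C\cK(f)$.

{\bf Step 1: a path.} For distinct $z,z',z''\in\Lambda^e$, the exchange of $z,z''$ is obtained by exchanging $z',z''$, then $z,z'$, then $z',z''$. Therefore
\begin{equation}\label{eq:triangle}
d(z,z'')\le\kappa\,d(z,z')+C\,d(z',z''),
\end{equation}
with $\kappa\le C$. If $z'$ and $z''$ have the same type, their exchange preserves the conditional law, and we can take $\kappa=1$.

We claim that along a self-avoiding path $z_0\sim z_1\sim\dots\sim z_m$ with at most $q$ types,
\[
d(z_0,z_m)\le C_q\sum_{i=1}^md(z_{i-1},z_i).
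\]
Let $0=i_0<\dots<i_r$ be the indices of the sites that have the type of $z_0$. By \eqref{eq:triangle} with $\kappa=1$, we have $d(z_0,z_{i_r})\le C\sum_jd(z_{i_{j-1}},z_{i_j})$. The stretch strictly between $i_{j-1}$ and $i_j$, if it is non-empty, has at most $q-1$ types. Induction on $q$ and two applications of \eqref{eq:triangle} bound $d(z_{i_{j-1}},z_{i_j})$ by a constant times the corresponding part of the sum. The stretch after $i_r$ is treated in the same way. This proves the claim.

{\bf Step 2: averaging over paths.} Suppose that $z_m\in\partial\Lambda^e$. A flip at $z_0$ is a flip at $z_m$ preceded and followed by the exchange of $z_0,z_m$. So
\[
\|\nabla_{z_0}f\|\le C\sum_{i=1}^md(z_{i-1},z_i)+C\,\mathsf K^{1/2}.
\]
Take the random path that moves up or right according to a P\'olya urn, and stop it at $\partial\Lambda^e$. After $r$ steps the unstopped path is uniformly distributed on $r+1$ sites. So the squares of the probabilities of using the various edges have sum at most $\sum_{r\le2L}(r+1)^{-1}$. Averaging and using the Cauchy--Schwarz inequality, we get
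\begin{equation}\label{eq:even}
\max_{z\in\Lambda^e}\|\nabla_zf\|^2\le C\log L\;\mathsf K.
\end{equation}

{\bf Step 3: the other sites.} Let $x\notin\Lambda^e$. A flip at $x$ is a flip at $z(x)$ preceded and followed by the exchange of $x,z(x)$. Outside $\Lambda^e$, each configuration visited agrees with $\eta$ or with $\eta^x$. By \eqref{eq:even},
\begin{equation}\label{eq:other}
\|\nabla_xf\|^2(\eta)\le C\log L\,\big(\mathsf K(\eta)+\mathsf K(\eta^x)\big).
\end{equation}
Taking means in \eqref{eq:even} and \eqref{eq:other} gives the second assertion.

The flip at $x$ changes the conditional law on $\Lambda^e$ only at the at most two neighbors $z\in\Lambda^e$ of $x$. Couple the two laws so that they agree elsewhere. The triangle inequality gives $|\nabla_xg|\le C\|\nabla_xf\|+C\sum_z\|\nabla_zf\|$, with the sum over these neighbors. So $(\nabla_xg)^2$ is also bounded by the right side of \eqref{eq:other}. For $x\in\Lambda^e$ we have $\nabla_xg=0$. Hence
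\[
\sum_x\mu_h[a_x(\nabla_xg)^2]\le C\log L\;\mu_h\Big[\mathsf K(\eta)\sum_x\big(a_x(\eta)+a_x(\eta^x)\big)\Big]\le C\log L\;\cK(f).\qedhere
\]
\end{proof}

The next proposition is the central estimate of the paper.

\begin{proposition}\label{prop:main}
There is $C$ such that, if $n\in[1,L]$ and $|h|n\le(\log L)^{-C}$, then for all $f$
\[
\mu_h[f^2\one_{E_n}]\le\ell n^2\,\cK(f)+\tfrac12\mu_h[f^2].
\]
\end{proposition}

\begin{proof}
For every function $g$,
\begin{equation}\label{eq:tilt}
\big(\nabla_y(ge^{h|\eta|/2})\big)^2\le Ce^{h|\eta|}\big((\nabla_yg)^2+h^2g^2\big).
\end{equation}
Apply Proposition \ref{prop:adm} to $ge^{h|\eta|/2}$. Since $\sum_ya_y\le1$,
\[
\mu_h[g^2\one_{E_n}]\le\ell n^2\sum_y\mu_h[a_y(\nabla_yg)^2]+\big(\tfrac14+\ell n^2h^2\big)\mu_h[g^2].
\]
Take $g=\mu_h[f^2\mid\cH]^{1/2}$. The event $E_n$ is $\cH$-measurable, so Lemma \ref{lem:move} gives the claim.
\end{proof}

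\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:life}}

Let $\nu=\nu_{\Gamma_0}$ and $n=R\log L$. We take the constant $C$ of the theorem so large that $R\ge k^3$, that $24|h|n\le1$, and that Proposition \ref{prop:main} applies with $\min(n,L)$.

{\bf Static estimates.} Adding a contour $\gamma$ changes the number of particles by at most $|\gamma|^2$. If $|\gamma|\le24n$, it therefore multiplies the $\mu_h$-weight by a factor between $(u/e)^{|\gamma|}$ and $(eu)^{|\gamma|}$. This applies to all small contours, and to all contours of a configuration with $N\le2n$. Erasing the large contours, we obtain
\begin{equation}\label{eq:static1}
\mu_h[e^N\one_{N\le2n}]\le\mu_h(N=0)\prod_{\gamma\text{ large}}\big(1+(e^2u)^{|\gamma|}\big)\le2\mu_h(N=0).
\end{equation}
Erasing the contours that meet $\supp\Gamma_0$ shows that, given $N=0$, there is no such contour with probability at least $e^{-R}$. On this event we can add $\Gamma_0$. Hence
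\begin{equation}\label{eq:static2}
\mu_h(\Gamma=\Gamma_0)\ge e^{-CR}\mu_h(N=0).
\end{equation}

{\bf Upper bound.} Let $\sigma$ be the exit time from $E=\{0<N\le n\}$. If $f$ vanishes outside $E$, Proposition \ref{prop:main} gives $\mu_h[f^2]\le\ell n^2\cK(f)$. So the process killed at $\sigma$ has principal eigenvalue at least $1/(\ell n^2)$. By the Cauchy--Schwarz inequality, \eqref{eq:static1} and \eqref{eq:static2},
\[
\PP_\nu(\sigma>t)\le\Big(\frac{\mu_h(E)}{\mu_h(\Gamma=\Gamma_0)}\Big)^{1/2}e^{-t/(\ell n^2)}\le\exp\Big(CR-\frac t{\ell n^2}\Big).
\]
This is at most $e^{-2R}$ for some $t\le\ell R^3$.

If $\sigma\ne\tau$, then by \eqref{eq:lip} the process jumps into $\{n<N\le2n\}$ at time $\sigma$. In the stationary process, jumps into this set occur at rate at most $CL^2\mu_h(n<N\le2n)$. Therefore
\[
\PP_\nu(\sigma\le t,\ \sigma\ne\tau)\le CL^2t\,\frac{\mu_h(n<N\le2n)}{\mu_h(\Gamma=\Gamma_0)}\le CL^2t\,e^{CR-R\log L}\le e^{-2R}.
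\]
This proves (i).

{\bf Lower bound.} Let $\Sigma\subset\Int\Gamma_0$ be a square of side at least $\rho R$. Its side is at most $R$. Put
\[
\varphi(x)=\frac{(\dist(x,\Z^2\setminus\Sigma)-1)_+}R,\qquad\Phi(\eta)=\sum_x\varphi(x)\eta(x),\qquad M=\sum_x\varphi(x)\ge c\rho^3R^2.
\]
Then $0\le\varphi\le1$, $\varphi$ vanishes on $\partial^-\Lambda$, and $\sum_{\{x,y\}}(\varphi(x)-\varphi(y))^2\le2$.

For a small contour $\gamma$, let $x_\gamma=(2k)^{-1}\sum_{x\in\Int\gamma}\varphi(x)$, so that $x_\gamma\le|\gamma|$. Let $X=2k\sum_\gamma x_\gamma$, where the sum is over the small contours of $\eta$. Then $\Phi\ge M-X$ on $\{\Gamma=\Gamma_0\}$, and $\Phi\le X$ on $\{N=0\}$. By the Peierls bound with $eu$ in place of $u$,
\[
\mu_h[e^{X/(2k)}\mid\Gamma]\le\prod_\gamma\big(1+(e^{x_\gamma}-1)(eu)^{|\gamma|}\big)\le\exp\Big(\sum_\gamma x_\gamma(e^2u)^{|\gamma|}\Big)\le e^{M/(12k)}.
\]
Hence
\begin{equation}\label{eq:X}
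\mu_h(X>M/3\mid\Gamma)\le e^{-M/(12k)}.
\end{equation}

Let $E'=\{\Gamma=\Gamma_0,\,X\le M/3\}$ and $E''=\{N=0,\,X\le M/3\}$. Then $\Phi\ge2M/3$ on $E'$ and $\Phi\le M/3$ on $E''$. For $0\le\lambda\le1$, reversibility gives
\[
\mu_h\big[e^{\lambda\Phi}f\,\cL(e^{-\lambda\Phi}f)\big]\le\mu_h[f^2]\sum_{\{x,y\}}\big(\cosh(\lambda(\varphi(x)-\varphi(y)))-1\big)\le2\lambda^2\mu_h[f^2].
\]
So $e^{\lambda\Phi}e^{s\cL}e^{-\lambda\Phi}$ has norm at most $e^{2\lambda^2s}$ on $L^2(\mu_h)$, and
\[
\mu_h[\one_{E'}\,e^{s\cL}\one_{E''}]\le\big(\mu_h(E')\mu_h(E'')\big)^{1/2}e^{-\lambda M/3+2\lambda^2s}.
\]
Together with \eqref{eq:static2} and \eqref{eq:X}, this yields
\[
\PP_\nu(N(\eta_s)=0)\le e^{CR}\big(2e^{-M/(12k)}+e^{-\lambda M/3+2\lambda^2s}\big).
\]
Take $\lambda=\kappa/R$, with $\kappa$ a large constant depending on $\rho$. The right side is then at most $e^{-2R}$ for all $s\le R^3/\kappa^2$. After time $\tau$, the process makes no jump for a time $L^{-2}$ with probability at least $c$. Hence, for $t=R^3/(2\kappa^2)$,
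\[
\PP_\nu(\tau\le t)\le CL^2\int_0^{t+1}\PP_\nu(N(\eta_s)=0)\,ds\le e^{-R}.
\]
This proves (ii).\qed

\subsection{Proof of Theorems \ref{thm:gap} and \ref{thm:liquid}}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Subtract a constant from $f$ so that $\tilde f=fe^{h|\eta|/2}$ satisfies $\mu[\tilde f\mid N=0]=0$. By \eqref{eq:G3}, $\mu[\tilde f^2\one_{N=0}]\le\ell\cD(\tilde f)$. By \eqref{eq:tilt} and the second assertion of Lemma \ref{lem:move}, this implies
\[
\mu_h[f^2\one_{N=0}]\le\ell L^2\cK(f)+\ell L^2h^2\mu_h[f^2]\le\ell L^2\cK(f)+\tfrac14\mu_h[f^2].
\]
Adding Proposition \ref{prop:main} with $n=L$, we get $\Var_{\mu_h}(f)\le\mu_h[f^2]\le\ell L^2\cK(f)$.

For the lower bound take $f=\sum_x(1-|x|/L)\eta(x)$. Then $\cK(f)\le C$, while conditional independence gives $\Var_{\mu_h}(f)\ge\mu_h[\Var(f\mid\cH)]\ge cL^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liquid}]
Here $R=8L+4$. Every contour satisfies $|h|\,|\Int\gamma|\le|h|(2L+1)|\gamma|\le|\gamma|$, so the Peierls bound gives $\mu_h(N=0)\to1$. By Theorem \ref{thm:life}(ii) with $\rho=1/4$, we have $\PP_\nu(N(\eta_t)=0)\to0$ for $t\le cL^3$. This proves the first assertion.

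By \eqref{eq:static2}, the density of $\nu$ with respect to $\mu_h$ is at most $e^{CL}$. The total variation distance at time $t$ is therefore at most $\exp(CL-t/t_{\rm rel})$, and the second assertion follows from Theorem \ref{thm:gap}.
\end{proof}

\end{document}
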